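\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title{General Convergence of the Shifted LR Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Rutishauser's LR algorithm with the Rayleigh shift converges for almost every complex matrix, and with Wilkinson's shift for almost every complex tridiagonal matrix. For every matrix with simple eigenvalues, Ostrowski's two-sided Rayleigh quotient iteration and Newton's method for an eigenpair converge from almost every complex starting point. These iterations move along the invariant tori of the superintegrable Toda system, and we show that they expand Haar measure there.
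\end{abstract}

\maketitle

\section*{Introduction}

The LR algorithm of Rutishauser \cite{Ru} and the Rayleigh quotient iteration are the ancestors of most methods now used to compute eigenvalues. Without shifts, the LR and QR algorithms are time one maps of Toda flows \cite{Sy,DLT}, and their convergence is well understood \cite{W1}.

In practice these algorithms are run with shifts computed from the current iterate. Near a solution this gives quadratic or cubic convergence \cite{O,WE}. Far from a solution it gives a nonlinear dynamical system, which may have attractors other than the solutions. The best one can hope for is the following property, a variant of a notion due to Smale \cite{Sm}.

\begin{defn}
An iteration is {\it generally convergent} if, for Lebesgue almost all initial data, all iterates are defined and converge to a solution.
\end{defn}

For the usual Rayleigh quotient iteration the answer depends on symmetry.

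\begin{thm}\cite{BS1,BS2}
\begin{enumerate}
\item For a real symmetric matrix, the Rayleigh quotient iteration converges from almost every starting vector.
\item There is an open set of real nonsymmetric matrices, each of which has an open set of real starting vectors from which it does not converge.
\end{enumerate}
\end{thm}

The positive results for classical shifts rest on a quantity that decreases along the iteration. Such quantities are available for Hermitian, unitary and, in part, normal matrices \cite{W2,P,Ba,WG}. For nonnormal matrices Ostrowski \cite{O} introduced a two-sided iteration which restores cubic convergence. Parlett \cite{P} pointed out that the monotonicity is then lost, and with it the global theory. The shifted LR algorithm has the same defect. To our knowledge it has remained open whether either method is generally convergent. The strongest global result we know for nonnormal matrices is that of Banks, Garza-Vargas and Srivastava \cite{BGS}. They design new shifts for the QR algorithm, with degree depending on the eigenvector condition number, so their theorem does not concern the classical iterations.

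Experience with root finding suggests a negative answer. Newton's method for polynomials is not generally convergent, and in degree at least four no rational iteration in one variable is \cite{Mc}. In several variables there are generally convergent schemes, such as repeated squaring modulo the polynomial \cite{C}, but the classical Weierstrass method, which is Newton's method for the Vi\`ete equations, again fails \cite{RSS}.

Here we show that the answer is positive. We prove the following.
\begin{itemize}
\item The LR algorithm with the Rayleigh shift is generally convergent on complex matrices of any band shape, including full, Hessenberg and tridiagonal ones. On tridiagonal matrices the same holds for Wilkinson's shift (Theorem \ref{main}). With Francis shifts of any degree it deflates almost every Hessenberg matrix (Theorem \ref{francis}).
\item For every matrix with simple eigenvalues, the two-sided Rayleigh quotient iteration and Newton's method for an eigenpair are generally convergent (Theorem \ref{newton}).
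\item The QR algorithm has a single shift strategy which converges almost surely on every unreduced Hessenberg matrix with simple eigenvalues. On normal matrices with simple eigenvalues, Francis shifts of any degree deflate almost surely (Theorem \ref{qr}).
\end{itemize}
All statements are about exact arithmetic and complex initial data. We make no claim about rounding errors, about real initial data, or about the QR algorithm with classical shifts on nonnormal matrices.

Our reduction to tori resembles the argument by which Reshetikhin and Schrader \cite{RS} proved superintegrability of the symmetric Toda system; see also \cite{DLNT,GS}. They show that an orbit of the Borel subgroup, acting by conjugation, meets the phase space in a copy of a torus in the centralizer, and they construct angle variables on these tori in the spirit of \cite{Mo}. A shifted step is also a conjugation by a triangular matrix. The iteration on a space of dimension up to $n^2$ therefore splits into iterations on tori of dimension $n-1$. Coordinates of this kind were used for the local study of symmetric shifted QR in \cite{LST}.

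The new point is that, in angle variables, a classical shift multiplies the invariant volume form by a constant. The resulting exponential growth of volume replaces the missing monotone quantity, since an orbit which does not converge can move through the torus only at linear speed. Maps of surfaces which rescale a logarithmic volume form have been studied in complex dynamics \cite{DL}; we use no results from that theory.

Section \ref{S1} describes the tori and their angle variables. Section \ref{S2} proves the expansion of Haar measure, and section \ref{S3} derives general convergence from it. Section \ref{S4} treats Newton's method, the two-sided iteration and the QR algorithm.

\section{The LR iteration and orbits of the Borel subgroup}\label{S1}

\subsection{The invariant tori}
Fix $n\ge2$ and $1\le\beta_\pm\le n-1$. Let $\cM$ be the space of complex $n\times n$ matrices with $X_{ij}=0$ whenever $i-j>\beta_-$ or $j-i>\beta_+$. The {\it Hessenberg case} is $\beta_-=1$, and the {\it tridiagonal case} is $\beta_-=\beta_+=1$. Let $B_+$ be the group of invertible upper triangular matrices and $N_-$ the group of unipotent lower triangular matrices.

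Suppose that $g$ commutes with $X\in\cM$ and that its leading principal minors are nonzero. Then $g=LR$ with unique $L\in N_-$ and $R\in B_+$, and we put
\begin{equation}\label{Xg}
X^g=L^{-1}XL=RXR^{-1}.
\end{equation}
The two expressions show that $X^g\in\cM$. A step of the {\it LR algorithm} is $X\mapsto X^{\pi(X)}$, where $\pi$ is a monic polynomial depending on $X$. The classical choices are these.
\begin{itemize}
\item The {\it Rayleigh shift}: $\pi(z)=z-X_{nn}$.
\item {\it Wilkinson's shift}: $\pi(z)=z-s$, where $s$ is the eigenvalue of the trailing $2\times2$ block closest to $X_{nn}$. Ties are broken by a fixed Borel rule depending on the two eigenvalues.
\item The {\it Francis shift} of degree $k\le n-1$: $\pi$ is the characteristic polynomial of the trailing $k\times k$ block.
\end{itemize}

The next statement is the counterpart, for the Gauss factorization, of the description of the fibers in \cite[section 3.2]{RS}.

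\begin{prop}\label{fiber}
The intersection $\Ad_{B_+}X\cap\Ad_{N_-}X$ consists of the matrices $X^g$. For a polynomial $f$ we have
\[
(X^g)^{f(X^g)}=X^{gf(X)},
\]
and one side is defined if and only if the other is.
\end{prop}
\begin{proof}
The equality $L^{-1}XL=RXR^{-1}$ holds exactly when $LR$ commutes with $X$. Next, $gf(X)=Lf(X^g)R$. So $f(X^g)=L'R'$ is equivalent to $gf(X)=(LL')(R'R)$.
\end{proof}

If $X$ has simple eigenvalues, its centralizer modulo scalars is the torus
\[
\T=(\C^*)^n/\C^*.
\]
Thus the whole trajectory of $X$, for any choice of shifts, lies in a family parametrized by an open subset of $\T$.

\subsection{Angle variables}
Let $X=V\mathrm{diag}(\la_1,\dots,\la_n)V^{-1}$ have simple eigenvalues and spectral projections $P_i$. Write $[j]=\{1,\dots,j\}$, and for $I\subset[n]$ with $|I|=j$ put
\[
C_I=\det V_{[j],I}\,\det (V^{-1})_{I,[j]} .
\]
We call $X$ {\it generic} if all $C_I$ are nonzero and, for each $i$, the distances $|\la_j-\la_i|$, $j\ne i$, are distinct.

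Almost every $X\in\cM$ is generic. Indeed, $\prod_IC_I$ is a holomorphic function on the connected set of matrices in $\cM$ with simple eigenvalues. It is nonzero at a tridiagonal matrix with nonzero off-diagonal entries, where each minor above is a nonzero multiple of a Vandermonde determinant. The condition on distances holds almost everywhere because the map from $\cM$ to characteristic polynomials is dominant.

Let $X$ be generic and $g=\sum_i g_iP_i$ invertible. By the Cauchy--Binet formula, the leading $j\times j$ minor of $g$ is $\sum_{|I|=j}C_I\prod_{i\in I}g_i$. By Jacobi's identity, the trailing $j\times j$ minor of $g^{-1}$ is
\begin{equation}\label{tau}
\tau_j=\sum_{|I|=j}C_{[n]\setminus I}\prod_{i\in I}g_i^{-1},\qquad \tau_0=1 .
\end{equation}
The case $j=1$ shows that $(P_i)_{nn}\neq0$. We define the {\it angle variables} of $X^g$ by
\[
w_i=(P_i)_{nn}/g_i,\qquad w=(w_1:\dots:w_n)\in\T .
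\]
The matrix $X^g$ is defined for $w$ outside a hypersurface. By Proposition \ref{fiber}, an LR step acts by
\begin{equation}\label{step}
w_i\mapsto w_i/\pi(\la_i).
\end{equation}
Since $L^{-1}=Rg^{-1}$, the last row of $L^{-1}$ is a multiple of $e_n^Tg^{-1}$, and its last entry is $1$. Hence for every polynomial $f$
\begin{equation}\label{row}
e_n^Tf(X^g)=\frac1{\sum_iw_i}\sum_i w_if(\la_i)\,\frac{e_n^TP_i}{(P_i)_{nn}}\,L .
\end{equation}

\begin{prop}\label{shifts}
Let $X$ be generic and $Y=X^g$. Let $\pi$ be the characteristic polynomial of the trailing $k\times k$ block of $Y$.
\begin{enumerate}
\item $f(Y)_{nn}=\sum_iw_if(\la_i)/\sum_iw_i$.
\item In the Hessenberg case, $\sum_ib_{ri}w_i\pi(\la_i)=0$ for $n-k<r\le n$. Here $b_{ri}=(V^{-1})_{ir}/(V^{-1})_{in}$ is independent of $g$, and all $k\times k$ minors of $(b_{ri})$ are nonzero.
\item In the tridiagonal case with $k=2$, $\sum_iw_i\pi(\la_i)=\sum_iw_i\la_i\pi(\la_i)=0$.
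\item In the Hessenberg case, $h_j(Y):=Y_{n-j+1,n-j}$ equals $h_j(X)\,\tau_{j-1}\tau_{j+1}/\tau_j^2$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from \eqref{row} and $Le_n=e_n$.

Let $Y$ be Hessenberg with trailing $k\times k$ block $M$. For $j\le k$, the last $k$ entries of $e_n^TY^j$ form the last row of $M^j$. So the last $k$ entries of $e_n^T\pi(Y)$ vanish, by the Cayley--Hamilton theorem. The last $k$ columns of $L$ span the same space as $e_{n-k+1},\dots,e_n$, and \eqref{row} gives the equations in (2). By Jacobi's identity, the minors of $(b_{ri})$ are nonzero multiples of the minors $\det V_{[n-k],[n]\setminus I}$.

In the tridiagonal case $Ye_n$ is a combination of $e_{n-1}$ and $e_n$. Hence $\pi(Y)_{nn}=(\pi(Y)Y)_{nn}=0$, and (3) follows from (1).

Finally, $Y=RXR^{-1}$ gives $h_j(Y)=h_j(X)R_{n-j+1,n-j+1}/R_{n-j,n-j}$. As $g^{-1}=R^{-1}L^{-1}$, the minor $\tau_j$ is the product of the last $j$ diagonal entries of $R^{-1}$. This gives (4).
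\end{proof}

Null sets can be detected torus by torus.

\begin{lem}\label{fubini}
A Borel set $\cN\subset\cM$ is null if and only if, for almost every $X$, the set of $w\in\T$ with $X^g\in\cN$ is null.
\end{lem}
\begin{proof}
Consider the rational map $\Psi(X,f)=X^{f(X)}$, where $f$ runs over polynomials of degree less than $n$. It is dominant, since $\Psi(X,1)=X$. A dominant rational map is a submersion from a Zariski open set onto a Zariski open set. So $\cN$ is null exactly when $\Psi^{-1}(\cN)$ is. For generic $X$ the map $f\mapsto w$ is dominant too, and Fubini's theorem finishes the proof.
\end{proof}

\section{Haar measure on the invariant tori}\label{S2}

\subsection{Shift rules}
In this section and in \ref{escape}--\ref{capture} we fix arbitrary distinct numbers $\la_1,\dots,\la_n$. Let $\cP_k$ be the set of monic polynomials of degree $k$ vanishing at no $\la_i$, where $1\le k\le n-1$. Write $[\pi]=(\pi(\la_1):\dots:\pi(\la_n))\in\T$.

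A {\it shift rule} of degree $k$ is a Borel map $w\mapsto\pi_w\in\cP_k$, defined almost everywhere on $\T$. Together with an integer $a\ge1$ it defines the map
\[
F(w)=w\,[\pi_w]^{-a}.
\]
We need three kinds of rules.
\begin{itemize}
\item[(G)] Given a $k\times n$ matrix $b$ whose $k\times k$ minors are all nonzero, $\pi_w$ is the solution of $\sum_ib_{ri}w_i\pi(\la_i)=0$ for all $r$. The {\it Rayleigh rule} is the case $k=1$, $b=(1,\dots,1)$. It gives $\pi_w=z-\alpha(w)$, where $\alpha(w)=\sum w_i\la_i/\sum w_i$.
\item[(W)] For $n\ge3$, $\pi_w=z-s$, where $s$ is the root closest to $\alpha(w)$ of the quadratic polynomial given by (G) with rows $(1)_i$ and $(\la_i)_i$.
\item[(H)] $\pi_w$ is the solution of $\sum_i|w_i|^2\pi(\la_i)\overline{q(\la_i)}=0$ for all $q$ with $\deg q<k$.
\end{itemize}
These rules are defined almost everywhere. Indeed, at a vector $w\in\C^n$ whose support $I$ has $k$ elements, the systems in (G) and (H) have the unique solution $\prod_{i\in I}(z-\la_i)$. So neither their determinants nor the functions $\pi_w(\la_l)$ vanish identically. By \eqref{step} and Proposition \ref{shifts}, the three versions of the LR algorithm act on $\T$ by rules (G) or (W) with $a=1$.

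Let $\Omega=\bigwedge_{i<n}d\log(w_i/w_n)$, and let $\vol$ be the corresponding Haar measure. We normalize it to be the product of Lebesgue measure in the variables $\log|w_i/w_n|$ and the uniform probability measure in the arguments.

\begin{defn}
The map $F$ is {\it expanding with ratio} $\theta<1$ if $\vol(F^{-1}E)\le\theta\,\vol(E)$ for all Borel sets $E\subset\T$.
\end{defn}

If $F$ is expanding, then preimages of null sets are null. So almost every orbit is defined for all time and avoids any given null set.

\subsection{Holomorphic rules}
For the rules (G) and (W), the point $w[\pi_w]$ is confined to a fixed subvariety. This alone determines the Jacobian.

\begin{lem}\label{jac}
Let $Z\subset\T$ be a subvariety of pure codimension $k$. Suppose that a rule of degree $k$ satisfies $w[\pi_w]\in Z$, and that almost every point has at most $d$ preimages under $F$. Then
\[
\vol(F^{-1}E)\le d\,(a+1)^{-2k}\,\vol(E).
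\]
\end{lem}
\begin{proof}
For an integer $\nu\ge1$ define
\[
\Phi_\nu:Z\times\cP_k\to\T,\qquad (\zeta,\pi)\mapsto\zeta[\pi]^{-\nu}.
\]
Both spaces have dimension $n-1$. We may discard the singular locus of $Z$, whose image under $\Phi_1$ is null. The pullback of $d\log(w_i/w_n)$ has the form $\xi_i-\nu\eta_i$, where $\xi_i$ is a form on $Z$ and $\eta_i$ is a form on $\cP_k$. In the wedge product only terms with exactly $k$ factors $\eta_i$ survive. Therefore
\[
\Phi_\nu^*\Omega=\nu^k\,\Phi_1^*\Omega .
\]
The map $\iota(w)=(w[\pi_w],\pi_w)$ satisfies $\Phi_1\iota=\mathrm{id}$ and $\Phi_{a+1}\iota=F$. Put $S=\iota(F^{-1}E)$. The area formula, applied first to $\Phi_1$ and then to $\Phi_{a+1}$, gives
\[
\vol(F^{-1}E)=\int_S\Phi_1^*\vol=(a+1)^{-2k}\int_S\Phi_{a+1}^*\vol\le d\,(a+1)^{-2k}\,\vol(E).\qedhere
\]
\end{proof}

\begin{prop}\label{expG}
For a rule (G), the map $F$ is expanding with ratio $(a+1)^{-k}$.
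\end{prop}
\begin{proof}
Take $Z=\{\zeta: b\zeta=0\}$. A preimage $w=w'[\pi]^a$ of $w'$ is determined by a solution $\pi\in\cP_k$ of
\[
\sum_ib_{ri}w'_i\,\pi(\la_i)^{a+1}=0\quad\text{for all }r .
\]
These solutions form the fiber of $\Phi_{a+1}$ over $w'$, which is finite for almost every $w'$. There are $k$ equations of degree at most $a+1$ in the $k$ coefficients of $\pi$. By B\'ezout's theorem we may take $d=(a+1)^k$ in Lemma \ref{jac}.
\end{proof}

For Wilkinson's shift the count by degree gives only $\theta=1$. One has to use that the closer root is chosen.

\begin{prop}\label{expW}
For the rule (W) with $a=1$, the map $F$ is expanding with ratio $3/4$.
\end{prop}
\begin{proof}
Let $s$ be the chosen root, $s'$ the other one, and $\zeta_i=w_i(\la_i-s)$. Then $\sum\zeta_i(\la_i-s')=\sum\zeta_i\la_i(\la_i-s')=0$. So $\zeta$ lies on the hypersurface
\[
Z=\Big\{\Big(\sum\zeta_i\Big)\Big(\sum\zeta_i\la_i^2\Big)=\Big(\sum\zeta_i\la_i\Big)^2\Big\}.
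\]
By Lemma \ref{jac} it suffices to show that almost every $w'$ has at most three preimages.

The condition that $s$ be a closest root, and the equation of $Z$, are invariant under complex affine changes of the $\la_i$. For almost every $w'$ we may therefore assume
\[
\sum w_i'=1,\qquad\sum w_i'\la_i=0,\qquad\sum w_i'\la_i^2=1 .
\]
Put $\mu=\sum w'_i\la_i^3$ and $c=\sum w'_i\la_i^4-\mu^2-1$. The number $c$ is the $3\times3$ Hankel determinant of these moments. It vanishes on vectors supported at two points and not on those supported at three, so it is a nonconstant rational function of $w'$. Thus we may assume $|c|\notin\{0,8\}$.

A preimage has the form $w_i=w_i'(\la_i-s)$. Let $M_j=\sum w_i'(\la_i-s)^j$, and put $t=1+s^2$ and $\chi=s^2-\mu s-1$. Direct expansion gives
\[
M_2=t,\qquad M_1M_3-M_2^2=\chi,\qquad M_2M_4-M_3^2=\chi^2+ct .
\]
The condition $\zeta\in Z$ says that $s$ is a root of the monic quartic $A(s)=\chi^2+ct$. If $t\ne0$, then $\alpha(w)-s=M_2/M_1$ and $s'-s=M_3/M_2$. Hence $|\alpha(w)-s|\le|\alpha(w)-s'|$ means $|t|^2\le|\chi|$. Since $|\chi|^2=|ct|$, every preimage satisfies
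\begin{equation}\label{valid}
|t|\le r:=|c|^{1/3}.
\end{equation}

Suppose that all four roots of $A$ satisfy \eqref{valid}. The corresponding values $t_1,\dots,t_4$ are the roots of $A(s)A(-s)$, viewed as a polynomial in $t$. With $\Delta=4+\mu^2$ we have
\[
\chi(s)\chi(-s)=t^2-\Delta t+\Delta,\qquad \chi(s)^2+\chi(-s)^2=2t^2+(2\Delta-16)t+16-2\Delta .
\]
So the first, third and fourth elementary symmetric functions of the $t_j$ are
\[
2(\Delta-c),\qquad 2(\Delta^2+c\Delta-8c),\qquad \Delta^2 .
\]
By \eqref{valid} their absolute values are at most $4r$, $4r^3$ and $r^4$. The last bound gives $|\Delta|\le r^2$. The first then gives $r^3\le r^2+2r$, that is $r\le2$. The second gives $8r^3\le2r^3+r^4+r^5$, that is $r\ge2$. Hence $|c|=8$, which was excluded.
\end{proof}

\subsection{The Hermitian rule}

\begin{prop}\label{expH}
For the rule (H) with $a=1$, the map $F$ is expanding with ratio $3^{-k}$.
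\end{prop}
\begin{proof}
If $F(w)=w'$, the equations (H) say that $\pi_w$ is a critical point of the function $\sum_i|w_i'|^2|\pi(\la_i)|^4$ on monic polynomials of degree $k$. This function is strictly convex, so $F$ is injective. It remains to show that the real Jacobian of $F$ in logarithmic coordinates is at least $3^k$.

Let $\mathcal H$ be the space of polynomials of degree less than $k$, viewed as a subspace of $\C^n$ with the inner product of weights $|w_i|^2$. Let $\Pi$ be the orthogonal projection onto $\mathcal H$. The differential of $F$ is $1-UW$. Here $W$ sends a variation $\dot u$ of $\log w$ to the variation $\dot\pi\in\mathcal H$ of $\pi=\pi_w$, and $Uq=q/\pi$. Differentiating (H) gives $\dot\pi=-\Pi(2\,\mathrm{Re}(\dot u)\,\pi)$. Thus
\[
WUq=-q-Jq,\qquad Jq=\Pi(\bar q\,\pi/\bar\pi).
\]
The Jacobian is $\det(1-WU)=\det(2+J)$, taken over $\mathbb R$. The operator $J$ is antilinear, has norm at most $1$, and is symmetric for the real part of the inner product. Its eigenvalues therefore come in $k$ pairs $\pm\kappa_j$ with $|\kappa_j|\le1$. So $\det(2+J)=\prod_j(4-\kappa_j^2)\ge3^k$.
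\end{proof}

\section{Escape from the torus and general convergence}\label{S3}

\subsection{Escape}\label{escape}
Let $\delta$ and $D$ be the smallest and the largest of the distances $|\la_i-\la_j|$, $i\ne j$. For $w\in\T$ let $y_1\ge\dots\ge y_n$ be the numbers $\log|w_i|$ in decreasing order, and put
\[
\sigma(w)=y_1-y_n,\qquad \gamma(w)=y_1-y_{k+1}.
\]
Sorting by the index of the smallest coordinate, we find $\vol\{\sigma\le t\}=nt^{n-1}$.

\begin{lem}\label{speed}
For any rule of degree $k$,
\[
\sigma(Fw)\le\sigma(w)+\gamma(Fw)+K,\qquad K=ak\log(3D/\delta).
\]
\end{lem}
\begin{proof}
Let $s_1,\dots,s_k$ be the roots of $\pi_w$. After rescaling $Fw$, the step adds to $\log|w_i|$ the nonnegative number
\[
a\sum_{l=1}^k\log\frac{\max_j|\la_j-s_l|}{|\la_i-s_l|}.
\]
If $|\la_i-s_l|\ge\delta/2$, the $l$-th ratio is at most $1+2D/\delta\le3D/\delta$. For each $l$ this condition fails for at most one $i$. So all but at most $k$ of the increments are at most $K$. For the new ordered values this gives $y'_{k+1}\le y_1+K$ and $y'_n\ge y_n$. Now write $\sigma(Fw)=\gamma(Fw)+y'_{k+1}-y'_n$.
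\end{proof}

\begin{thm}\label{esc}
Let $F$ be expanding with ratio $\theta$. For all $t,\rho>0$ and $m\ge1$,
\begin{multline*}
\vol\{w:\ \sigma(w)\le t,\ \ \gamma(F^jw)\le\rho\ \text{ for }1\le j\le m\}\\
\le n\,\theta^m\,\big(t+m(\rho+K)\big)^{n-1}.
\end{multline*}
In particular, $\limsup_m\gamma(F^mw)=\infty$ for almost every $w$.
\end{thm}
\begin{proof}
By Lemma \ref{speed}, $F^m$ maps this set into $\{\sigma\le t+m(\rho+K)\}$. This gives the inequality. Let $m\to\infty$, and take the union over integers $t$ and $\rho$.
\end{proof}

\subsection{Capture}\label{capture}
For rules of degree one, a single large value of $\gamma$ forces convergence. Write $\pi_w=z-s(w)$, and put
\[
\eps_i(w)=\sum_{j\ne i}|w_j/w_i|,\qquad \eps_*=(\delta/16D)^2 .
\]

\begin{lem}\label{cap}
Consider the Rayleigh rule, the rule (W), or the rule (H) with $k=1$. If $\eps=\eps_i(w)\le\eps_*$, then $|s(w)-\la_i|$ is at most $2D\eps$, $4D\sqrt\eps$ or $D\eps^2$ respectively. Moreover,
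\[
\eps_i(Fw)\le\big(2|s(w)-\la_i|/\delta\big)^a\,\eps\le\eps/2 .
\]
\end{lem}
\begin{proof}
Normalize $\sum w_j=1$. Then $\sum_{j\neq i}|w_j|\le\eps/(1-\eps)\le2\eps$, so $|\alpha-\la_i|\le2D\eps$ for $\alpha=\alpha(w)$. This is the first bound. The third follows in the same way from $s=\sum|w_j|^2\la_j/\sum|w_j|^2$.

For (W), expanding $\sum w_j(\la_j-s)(\la_j-s')=0$ around $\alpha$ gives
\[
(\alpha-s)(\alpha-s')=-\sum w_j(\la_j-\alpha)^2=(\alpha-\la_i)^2-\sum w_j(\la_j-\la_i)^2 .
\]
The right side has absolute value at most $4D^2\eps$. Hence $|\alpha-s|\le2D\sqrt\eps$, and the second bound follows.

In all three cases $|s-\la_i|\le\delta/4$. So $|s-\la_j|\ge\delta/2$ for $j\ne i$, which gives the last assertion.
\end{proof}

\begin{cor}\label{conv}
Consider the Rayleigh rule with any $a\geq 1$, or the rule (W), or the rule (H) with $k=1$, the last two with $a=1$. For almost every $w$ there is an index $i$ such that $s(F^mw)\to\la_i$ and
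\[
\eps_i(F^mw)=O\big(\exp(-c\,p^m)\big)
\]
for some $c>0$. Here $p=a+1$, $3/2$ or $3$ respectively.
\end{cor}
\begin{proof}
The map $F$ is expanding by Propositions \ref{expG}--\ref{expH}. By Theorem \ref{esc}, almost every orbit reaches a point where $\gamma>\log(n/\eps_*)$. There $\eps_i<\eps_*$ for the index $i$ of the largest coordinate. From then on Lemma \ref{cap} applies at every step and gives $\eps_i(Fw)\le\min(\eps_i(w)/2,\,C\eps_i(w)^p)$.
\end{proof}

\begin{remark}
The proof is quantitative. By Theorem \ref{esc}, the points of a fixed compact set which are not captured within $m$ steps have volume $O(m^{n-1}\theta^m)$.
\end{remark}

\subsection{Convergence of the LR algorithm}

\begin{thm}\label{main}
Consider the LR algorithm with the Rayleigh shift on any of the spaces $\cM$, or with Wilkinson's shift on tridiagonal matrices of size $n\ge3$. For almost every $X_0\in\cM$, all iterates $X_m$ are defined and converge to an upper triangular matrix. The off-diagonal entries of the last row of $X_m$ are $O(\exp(-c\,p^m))$ for some $c>0$, with $p=2$ for the Rayleigh shift and $p=3/2$ for Wilkinson's shift.
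\end{thm}
\begin{proof}
By Lemma \ref{fubini} it is enough to fix a generic $X$ and to prove the statement for $X_0=X^g$ and almost every $w$. Almost every orbit of $F$ avoids the hypersurfaces where a leading principal minor of $g$ vanishes. So by Propositions \ref{fiber} and \ref{shifts}, all iterates are defined, and
\[
X_m=X^{g(m)},\qquad g(m)_j=g_j\prod_{l<m}(\la_j-s_l),\qquad s_l=s(F^lw).
\]
By Corollary \ref{conv}, $s_l\to\la_i$ for some $i$. Hence $|g(m)_j|^{1/m}\to|\la_j-\la_i|$ for every $j$. These limits are distinct because $X$ is generic. Relabel the eigenvalues so that they decrease with $j$; then $i=n$.

Write $g(m)=L_mR_m$. For $r>j$ let $I_r=[j-1]\cup\{r\}$. The entry $(L_m)_{rj}$ is the quotient of the minors of $g(m)$ in rows $I_r$ and $[j]$, both taken in columns $[j]$. Thus
\[
(L_m)_{rj}=\frac{\sum_{|I|=j}\det V_{I_r,I}\,\det(V^{-1})_{I,[j]}\prod_{l\in I}g(m)_l}{\sum_{|I|=j}C_I\prod_{l\in I}g(m)_l}.
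\]
The product with $I=[j]$ exceeds all the others by an exponentially growing factor, and $C_{[j]}\ne0$. So
\[
(L_m)_{rj}\to\det V_{I_r,[j]}/\det V_{[j],[j]} .
\]
This says that $L_m\to L_\infty$, where $V=L_\infty R_\infty$ is the Gauss factorization of $V$. Consequently
\[
X_m\to L_\infty^{-1}XL_\infty=R_\infty\,\mathrm{diag}(\la_1,\dots,\la_n)\,R_\infty^{-1},
\]
which is upper triangular. Finally, $L_m$ is bounded, so \eqref{row} with $f(z)=z-\la_n$ shows that $e_n^T(X_m-\la_n)=O(\eps_n(F^mw))$. The rate now follows from Corollary \ref{conv}.
\end{proof}

With shifts of higher degree the algorithm is run with {\it deflation}. When a subdiagonal entry falls below a given tolerance, it is set to zero and the two diagonal blocks are treated separately. On a block of size $n'\ge2$ we use shifts of degree $\min(k,n'-1)$.

\begin{thm}\label{francis}
In the Hessenberg case, consider the LR algorithm with the Francis shift of degree $k$. For almost every $X_0\in\cM$, all iterates are defined and
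\[
\liminf_{m\to\infty}\ \min_{1\le j\le k}|h_j(X_m)|=0 .
\]
For any positive tolerance and almost every $X_0$, the algorithm with deflation reaches triangular form in finitely many steps.
\end{thm}
\begin{proof}
Again fix a generic $X$ and take $X_0=X^g$. The step is given by a rule (G), so for almost every $w$ all iterates are defined and $\gamma(F^mw)$ is unbounded. Hence for some $j\le k$ the gap $y_j-y_{j+1}$ is unbounded along the orbit.

By \eqref{tau}, $\tau_l$ is a combination of the monomials $\prod_{i\in I}w_i$, $|I|=l$, with fixed nonzero coefficients. So $|\tau_l|\le Ce^{y_1+\dots+y_l}$ for every $l$. When $y_j-y_{j+1}$ is large, one monomial dominates $\tau_j$, and $|\tau_j|\ge C^{-1}e^{y_1+\dots+y_j}$. Proposition \ref{shifts}(4) then gives
\[
|h_j(X_m)|\le C'e^{y_{j+1}-y_j},
\]
which proves the first claim.

The preimage of a null subset of $\cM$ under one step is null. This follows from Lemma \ref{fubini}, used in both directions, and the same property of $F$. So for almost every $X_0$, no diagonal block of any $X_m$ lies in the exceptional null set for its size. The second claim follows by induction on $n$.
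\end{proof}

\section{The relation to Newton's method and to the QR algorithm}\label{S4}

In this section $A$ is an arbitrary complex $n\times n$ matrix with simple eigenvalues $\la_i$ and spectral projections $P_i$. No further genericity is assumed.

\subsection{Vector iterations}
Ostrowski's {\it two-sided Rayleigh quotient iteration} acts on a column $x$ and a row $v$, both taken up to scalars, by
\[
s=\frac{vAx}{vx},\qquad x'=(A-s)^{-1}x,\qquad v'=v(A-s)^{-1}.
\]
Next, let $\ell$ be a linear form vanishing on no eigenvector of $A$. {\it Newton's method} for the equation $Ax=sx$, on the space of pairs $(x,s)$ with $\ell(x)=1$, is given by
\begin{equation}\label{N}
(A-s)x'=(s'-s)x,\qquad\ell(x')=1;
\end{equation}
see \cite{PW}.

\begin{thm}\label{newton}
Both iterations are generally convergent. From almost every starting point, the first converges cubically to a pair of right and left eigenvectors with the same eigenvalue, and the second converges quadratically to an eigenpair. If reaching an exact eigenvalue is counted as convergence, the successful starting points contain an open dense set of full measure.
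\end{thm}
\begin{proof}
For the two-sided iteration put $w_i=vP_ix$. Then $s=\alpha(w)$ and $w_i'=w_i/(\la_i-s)^2$. This is the Rayleigh rule with $a=2$.

For Newton's method put $w_i=\ell(P_ix)$. Applying $\ell$ to \eqref{N} gives $s'=\ell(Ax')=\alpha(w')$, while $w'_i$ is proportional to $w_i/(\la_i-s)$. So after the first step we have the Rayleigh rule with $a=1$.

In both cases the map from starting points to $\T$ is dominant, so Corollary \ref{conv} applies to almost every starting point. At each step $P_jx$ is divided by $\la_j-s$, and so is $vP_j$. Hence the distance of $x$ from the $i$-th eigenline is $O(\eps_i)$ for Newton's method. For the two-sided iteration, the distances of $x$ and $v$ from the $i$-th eigenlines are $O(\eps_i^{1/2})$. This gives the rates.

The starting points whose orbit enters a region $\eps_i<\eps_*$ after finitely many well defined steps form an open set. It has full measure, so it is dense. By Lemma \ref{cap}, such an orbit converges unless some shift equals $\la_i$.
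\end{proof}

\begin{cor}
Let $P$ be a monic complex polynomial of degree $n\ge2$ with simple roots. Newton's method for the equation
\[
(z-s)\,H(z)=P(z),
\]
whose unknowns are $s$ and the monic polynomial $H$ of degree $n-1$, is generally convergent.
\end{cor}
\begin{proof}
Let $A$ be multiplication by $z$ on $\C[z]/(P)$, and let $\ell$ be the coefficient of $z^{n-1}$. For monic $H$ we have $(A-s)H=(z-s)H-P$. The eigenvectors of $A$ are the polynomials $P/(z-\la_i)$, on which $\ell=1$.
\end{proof}

This iteration is closely related to the third stage of the Jenkins--Traub method \cite{JT}, where convergence is secured by a preliminary stage with a fixed shift. The corollary needs no such stage.

\subsection{The QR algorithm}
A QR step factors $\pi(X_m)=Q_mR_m$ with $Q_m$ unitary and sets $X_{m+1}=Q_m^*X_mQ_m$. A Hessenberg matrix is {\it unreduced} if all its subdiagonal entries are nonzero.

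\begin{thm}\label{qr}
\begin{enumerate}
\item Let $X_0=A$ be unreduced Hessenberg. Given $u_0\in\C^n$, run the QR algorithm with the single shifts
\[
s_m=\frac{e_n^TX_mu_m}{e_n^Tu_m},\qquad u_{m+1}=Q_m^*u_m .
\]
For almost every $u_0$, the shifts converge to an eigenvalue, and $h_1(X_m)=O(\exp(-c\,2^m))$ for some $c>0$.
\item Let $A$ be normal, and let $X_0=U^*AU$ be Hessenberg, where $U$ is unitary with last column $u$. For almost every unit vector $u\in\C^n$, the QR algorithm with the Francis shift of degree $k$ satisfies $\liminf_m\min_{j\le k}|h_j(X_m)|=0$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $p_m$ be the product of the first $m$ shift polynomials, and let $Q=Q_0\cdots Q_{m-1}$. Then $p_m(X_0)=QR$ with $R$ upper triangular, and $X_m=Q^*X_0Q$. So the last row $x_m$ of $Q^*$ is a multiple of $e_n^Tp_m(X_0)^{-1}$.

(1) We have $s_m=x_mAu_0/x_mu_0$. This is the Rayleigh rule with $a=1$ for $w_i=x_mP_iu_0$. Since $A$ is unreduced, its eigenvectors have nonzero last entry. Thus $e_n^TP_i\ne0$, and the map from $u_0$ to the initial point of $\T$ is dominant. Apply Corollary \ref{conv}, and note that
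\[
\|e_n^T(X_m-\la_i)\|=\|x_m(A-\la_i)\|=O(\eps_i).
\]

(2) Let $w_i$ be the coordinates of the unit row $x_mU^*$ in an orthonormal basis of left eigenvectors of $A$. Initially these are the coordinates of $u^*$, and a step acts by \eqref{step}. While $w\in\T$, the matrix $X_m$ is unreduced, so the rows $e_n^Tq(X_m)$ with $\deg q<k$ span the last $k$ coordinate directions. The last $k$ entries of $e_n^T\pi(X_m)$ vanish, as in Proposition \ref{shifts}. Hence the Francis shift is the rule (H). By Proposition \ref{expH} and Theorem \ref{esc}, for almost every $u$ some gap $y_j-y_{j+1}$ with $j\le k$ is unbounded along the orbit.

Let $N_j$ be the minimum of $\|e_n^Tf(X_m)\|=(\sum_i|w_if(\la_i)|^2)^{1/2}$ over monic $f$ of degree $j$. The Hessenberg form gives $N_j=|h_1\cdots h_j|$. Choosing $f$ to vanish at the $j$ eigenvalues with the largest $|w_i|$ gives $N_j\le Ce^{y_{j+1}}$. A monic polynomial of degree $j-1$ has absolute value at least $C^{-1}$ at one of any $j$ eigenvalues, so $N_{j-1}\ge C^{-1}e^{y_j}$. Thus $|h_j(X_m)|\le C^2e^{y_{j+1}-y_j}$.
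\end{proof}

The shift in (1) is $(X_m)_{nn}+h_1(X_m)(u_m)_{n-1}/(u_m)_n$. It is the Rayleigh shift with one correction term, and updating $u_m$ costs $O(n)$ operations per step. The case $k=1$ of (2) goes back to \cite{P}.

\section{Conclusion}

The shifted LR algorithm, the two-sided Rayleigh quotient iteration and Newton's method for eigenpairs are generally convergent over $\C$. The common reason is that they preserve the invariant tori of the Toda system and expand Haar measure on them.

The method suggests some further statements, which we have not proved.

\begin{itemize}
\item {\it Wilkinson's shift should be generally convergent for the LR algorithm on all complex Hessenberg matrices.} Lemma \ref{jac} still applies and a point has at most four preimages. What is missing is the reduction from four to three in Proposition \ref{expW}.

\item {\it For real matrices with real spectrum, the Rayleigh shift should converge almost everywhere in real arithmetic.} In this case the real Jacobian equals the bound for the number of preimages, so the volume argument is exactly critical.

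\item {\it For random matrices, the number of steps before capture should be at most a power of $\log n$.} Theorem \ref{esc} becomes effective only for $m$ of order $n\log n$, because it uses the volume of the whole torus.
\end{itemize}

\end{document}
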